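\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{url}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}{Observation}[section]
\newtheorem{newremark}{Remark}[section]

\newcommand{\real}{\mathbb{R}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\homo}{{\sf H}}
\newcommand{\cyc}{{\sf Z}}
\newcommand{\X}{{\sf X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\topic}[1]{\vspace{0.1in}\noindent{\bf #1}}

\title{Computing \v{C}ech and Alpha Persistence in $\mathbb{R}^3$\\ in Near-Optimal Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Persistent homology was introduced for the alpha complexes of a point set in
$\real^3$, which remain one of its principal inputs. For $n$ points whose
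Delaunay triangulation has $N$ simplices, the known worst-case bound for
computing the exact barcode is the one for arbitrary filtrations, $O(N^\omega)$,
where $\omega$ is the exponent of matrix multiplication. Since $N$ can be
quadratic, this is $O(n^{2\omega})$ in terms of the points. Does the geometry
help? We show that, given the Delaunay triangulation, the exact \v{C}ech
(equivalently, alpha) barcode in all degrees and over any field can be computed
deterministically in $O(N\log N+n^{1.915})$ time. No assumption is made on the
spread or the distribution of the points. The time is always subquadratic in
$N$. It is $O(n^2\log n)$ in the worst case, which is optimal up to the logarithm
because the barcode can have $\Omega(n^2)$ bars. The algorithm finds the short
bars in degree one by union-find. It reads the long bars from the linking
numbers between a sparse graph on the points and the Voronoi graph, using
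nested dissection.
\end{abstract}

\section{Introduction}
The barcode of a filtration with $N$ simplices can be computed in $O(N^\omega)$
time~\cite{MMS11}. Edelsbrunner and Parsa~\cite{EP14} showed that already the
Betti numbers of a complex in $\real^4$ are as hard as the rank of a sparse
matrix, for which no subquadratic algorithm is known. Subquadratic algorithms
must therefore be sought in special structure. Dey~\cite{Dey19} found such
structure in $\real^3$. He computed the persistence of a height function on an
embedded complex in $O(N\log N)$ time, and asked for which other natural classes
of filtrations an embedding can be exploited.

We address this question for the class with which the subject
began~\cite{ELZ02}: the unions of balls of growing radius around $n$ points in
$\real^3$. Their barcode is that of the \v{C}ech filtration, and also that of the
alpha filtration of the Delaunay triangulation. The size $N$ of this
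triangulation ranges from linear to quadratic in $n$. Degrees $0$ and $2$ reduce
to union-find~\cite{DE95,ELZ02}. For degree $1$ we know of no published worst-case
bound better than $O(N^\omega)=O(n^{2\omega})$, and even $\omega=2$ would leave
this at $O(n^4)$. The algorithms of Chen and Kerber~\cite{CK13} and of Kerber,
Sheehy, and Skraba~\cite{KSS16}, the latter for complexes with small separators,
are output-sensitive. They are faster when only a few long bars are requested.
Sparse filtrations~\cite{She13} have linear size but give approximate barcodes.
Proximity graphs have been used to shrink the matrices that arise for
Rips-type filtrations~\cite{CDT25,KMRT23}, after which a general reduction is
still run. In this paper, we compute the entire barcode exactly in
$O(N\log N+n^{1.915})$ time. The resulting worst-case bound $O(n^2\log n)$ is
within a logarithm of the largest possible output, which was determined by
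Edelsbrunner and Pach~\cite{EPach24}.

Our starting point is that a triangle inside a ball of radius $t$ has an edge of
length at most $\sqrt3\,t$. Within a narrow range of radii, therefore, every
triangle has at most two new edges, and the boundary matrix is essentially the
incidence matrix of a graph. This yields all short bars by union-find. For a long
bar there is a gap between the balls at its birth and the complement of the balls
at its death. The gap lets us compute linking numbers exactly on a coarse grid,
while the Voronoi edges retain the exact death times. There may be quadratically
many of these edges, but only linearly many cross a plane, which is enough for
a form of nested dissection.

Several tools are borrowed. Computing local pairs first is the strategy of the
chunk algorithm~\cite{BKR14}. Edelsbrunner, Kahle, and Kanazawa~\cite{EKK24} snap
cycles to a partition of space to show that few holes persist for long. Our
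sparse graph is a variant of Yao's~\cite{Yao82}. Nested
dissection~\cite{LRT79,AY13} was first applied to persistence in~\cite{KSS16}, and
our recursion over time is modeled on Eppstein's offline algorithm for spanning
trees~\cite{Epp94}.

\section{Background}
We work in the real RAM model with square roots. Homology has coefficients in a
fixed field $\ff$ whose operations take unit time. Let $2<\omega\le3$ be such
that $m\times m$ matrices over $\ff$ can be multiplied in $O(m^\omega)$ time. The
value $\omega=2.372$ is admissible for every field~\cite{ADW25}.

\subsection{Persistence of a point set}
Let $P\subset\real^3$ consist of $n$ points in general position: every subset of
at most four points is affinely independent, and no further point lies on its
smallest circumsphere. For $C\subseteq P$, let $\X_t(C)$ be the union of the
closed balls of radius $t$ centered at the points of $C$, and let
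$\X_t=\X_t(P)$. The {\em barcode of $P$} is the barcode of the filtration
$\{\X_t\}$. It is empty in degrees above $2$. In each degree, the number of bars
$[b,d)$ with $b\le s\le t<d$ is the rank of the map in homology induced by
$\X_s\subseteq\X_t$.

For a Delaunay simplex $\sigma$, let $\rho(\sigma)$ be the radius of its smallest
enclosing ball. The sublevel sets of $\rho$ are the {\em Delaunay--\v{C}ech}
complexes. Bauer and Edelsbrunner~\cite{BE17} proved that, for each radius, the
\v{C}ech complex collapses to the Delaunay--\v{C}ech complex, which collapses to
the alpha complex. With the nerve theorem, it follows that all three filtrations
have the barcode of $P$.

For a face $e$ of the Voronoi diagram, let $\alpha(e)$ be the least $t$ for which
$e$ meets $\X_t$. The set $e\cap\X_t$ is convex, since it is the intersection of
$e$ with one ball. A Voronoi edge has three {\em generators}, the points of $P$
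whose cells contain it.

\subsection{Pivots}
We use matrices in which each {\em index}, meaning a row or a column, is either
{\em static} or {\em timed}. The timed rows are linearly ordered, and so are the
timed columns. Let $\rk(i,j)$ be the rank of the submatrix formed by all static
indices, the first $i$ timed rows, and the first $j$ timed columns. Put
\[
\delta_j(i)=\rk(i,j)-\rk(i-1,j)\in\{0,1\}.
\]
Thus $\delta_j(i)=1$ when row $i$ is independent of the static and the earlier
rows, on the columns in question. This quantity is nondecreasing in $j$. We call
$(i,j)$ a {\em pivot} if $\delta_{j-1}(i)=0$ and $\delta_j(i)=1$. The number of
pivots in the first $i$ timed rows and $j$ timed columns is
\begin{equation}
\rk(i,j)-\rk(i,0)-\rk(0,j)+\rk(0,0).
\label{count-eq}
\end{equation}
In particular, the notion is symmetric in rows and columns. Without static
indices, the pivots form the rank profile matrix~\cite{DPS17}. If the columns of
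a boundary matrix are in filtration order and its rows are in reverse filtration
order, the pivots are the persistence pairs~\cite{CEM06}.

The {\em greedy basis} of an ordered list of vectors consists of those that are
independent of their predecessors. For $m$ vectors in $\ff^c$, it can be computed
in $O(mc^{\omega-1})$ time. Maximal nonsingular submatrices, inverses, and Schur
complements for a matrix with $m$ indices take $O(m^\omega)$
time~\cite{IMH82,JPS13}.

\topic{Overview and main results.}
Fix the constants
\[
\lambda=1.07,\qquad \eps=1/200,\qquad \eta=(2\omega+1)/3 .
\]
Every death in degree $1$ is the $\rho$-value of a Delaunay triangle. We cover
these values by disjoint {\em windows} $(r,\lambda r]$, repeatedly taking
$\lambda r$ to be the largest value not yet covered. The values of $r$ for
different windows differ by a factor of at least $\lambda$. A bar $[b,d)$ of
degree $1$ with $d\in(r,\lambda r]$ is {\em short} if $b>r/\lambda$, and
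{\em long} otherwise.

Section~\ref{short-sec} computes the short bars and the bars of degrees $0$ and
$2$. Section~\ref{long-sec} expresses the long bars as pivots of a family of
sparse matrices. Section~\ref{box-sec} distributes each of these matrices over an
octree with small separators, and Section~\ref{extract-sec} computes the pivots.
We obtain the following results.

\begin{theorem}
Let $P$ be a set of $n$ points in general position in $\real^3$, given with its
Delaunay triangulation, which has $N$ simplices. The barcode of $P$ in all degrees
can be computed deterministically in $O(N\log N+n^{\eta}\log^4n)$ time. Over every
field, this is $O(N\log N+n^{1.915})$.
\label{main1-thm}
\end{theorem}

\begin{theorem}
Given only the points, the barcode of $P$ can be computed deterministically in
$O(n^2\log n)$ time, and also in $O(N\log^2N+n^{1.915})$ time. In the worst case,
listing its bars takes $\Omega(n^2)$ time.
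\label{main2-thm}
\end{theorem}

\section{Short bars}
\label{short-sec}
We begin with the familiar union-find algorithm, stated for matrices.

\begin{proposition}
Suppose that a matrix has $m$ indices, all timed, and that each column has at
most two nonzero entries, each $\pm1$. Then its pivots can be computed in
$O(m\log m)$ time.
\label{uf-prop}
\end{proposition}
\begin{proof}
Process the columns in order, and call a row {\em free} if it is not yet in a
pivot. We maintain that, modulo the processed columns, every unit vector $e_i$ is
congruent to $0$ or to $\pm e_{i'}$ for a free row $i'$. A union-find structure
with signs stores these congruences.

They reduce the next column to $0$, to a nonzero multiple of $e_i$, or to
$\pm e_i\pm e_{i'}$, where $i<i'$ are free. In the first case the column has no
pivot. Otherwise its pivot is in row $i$, because the earlier nonzero reduced
columns have their first nonzero entries in distinct rows that are not free. We
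record $e_i\equiv0$ or $e_i\equiv\pm e_{i'}$ by one union.
\end{proof}

\begin{proposition}
The short bars, and all bars of degrees $0$ and $2$, can be computed in
$O(N\log N)$ time.
\label{short-prop}
\end{proposition}
\begin{proof}
Use the Delaunay--\v{C}ech filtration. An edge has two vertices, and a triangle
lies in at most two tetrahedra. So Proposition~\ref{uf-prop} applies to
$\partial_1$ and to the transpose of $\partial_3$, which gives degrees $0$ and $2$.

Fix a window $(r,\lambda r]$. In $\partial_2$, discard the edges with
$\rho\le r/\lambda$ and the triangles with $\rho>\lambda r$. These are final
segments of the row and column orders, so the pivots among the other indices do
not change. Among the other indices, edges with $\rho>\lambda r$ and triangles
with $\rho\le r/\lambda$ are now zero, and we discard them too. The short bars of
the window are the pivots of the remaining block that have positive length and
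die after $r$.

Three points in a ball of radius $t$ satisfy
$\sum_{i<j}|p_i-p_j|^2\le9t^2$. Hence the shortest edge of a remaining triangle
has
\[
\rho\le\tfrac{\sqrt3}{2}\lambda r<r/\lambda,
\]
because $\lambda^2<2/\sqrt3$. That edge has been discarded, so
Proposition~\ref{uf-prop} applies to the block. Each simplex occurs in $O(1)$
blocks.
\end{proof}

\section{Long bars and linking matrices}
\label{long-sec}
A long bar is born by radius $r/\lambda$ and is still alive at radius $r$. We use
this slack twice, first to sparsify the edges that create cycles and then to move
these edges onto a grid.

\topic{A sparse graph for the births.}
Partition the directions in $\real^3$ into $O(1)$ cones of angular diameter at
most $1/4$. Order the pairs of points by length, breaking ties arbitrarily. Let
$Y$ be the graph of those Delaunay edges $pq$ that come first among the Delaunay
edges in their cone at $p$, and likewise at $q$. It has bounded degree and can be
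built in $O(N)$ time. Let $Y_s$ consist of the edges of $Y$ of length at most $2s$.

\begin{proposition}
If $p,q\in P$ and $|p-q|\le2s$, then the segment $pq$ is homotopic in
$\X_{\lambda s}$, with fixed endpoints, to a path in $Y_s$.
\label{yao-prop}
\end{proposition}
\begin{proof}
We use induction on the order of pairs. Suppose that $pq\notin Y$, and let $m$ be
its midpoint. We claim that some $x\in P$ within distance $\lambda|p-q|/2$ of $m$
has both $px$ and $xq$ preceding $pq$.

If $pq$ is not Delaunay, take a point inside its diametral ball. Otherwise,
possibly after exchanging $p$ and $q$, an earlier edge $px$ makes an angle
$\theta\le1/4$ with $pq$. Scale so that $|p-q|=1$, and put $a=|p-x|\le1$. Then
\[
|x-q|^2=1+a(a-2\cos\theta)<1,\qquad
|x-m|^2=\tfrac14+a(a-\cos\theta)\le\tfrac14+\tfrac1{32}<\tfrac{\lambda^2}4 .
\]
This proves the claim. If some points lie in a ball of radius $t$, then the balls
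of radius $t$ around them cover their convex hull. So the triangle $pxq$ lies in
$\X_{\lambda s}$, and we apply induction to $px$ and $xq$.
\end{proof}

\topic{Clusters and grains.}
The following bookkeeping makes the running time independent of the spread of $P$.
Fix a window $(r,\lambda r]$. A {\em cluster} is the set of points of $P$ in a
component of $\X_{2r}$. A {\em grain} is the set of points in a component of
$\X_{\eps r/n}$, so it has diameter at most $2\eps r$. In each cluster $C$ choose
a largest grain. Call its points {\em heavy} and the other points of $C$
{\em light}. Let $L$ be the number of light points of $C$. Let $N_C$ be the
number of Voronoi edges $e$ with generators in $C$ and $r<\alpha(e)<2r$.

Up to radius $2r$ the filtration is a disjoint union over the clusters, so we
treat them separately. If $L=0$, then $\X_r(C)$ is star-shaped, and $C$ has no
long bar in this window. We skip such clusters.

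\begin{proposition}
Summed over all windows and clusters, $\sum L=O(n\log^2n)$ and $\sum N_C=O(N)$.
For all clusters with $L>0$, the light points, one heavy point, and the $N_C$
Voronoi edges can be listed in $O(N\log N+n\log^3n)$ total time.
\label{size-prop}
\end{proposition}
\begin{proof}
Let $p$ be light for $r$. Its cluster has at least twice as many points as its
grain, and lies in a single grain for every $r'\ge2nr/\eps$. Only $O(\log n)$
windows come between $r$ and $2nr/\eps$. The grain of $p$ can double in size at
most $\log_2n$ times, so $p$ is light in $O(\log^2n)$ windows. A Voronoi edge is
counted in $O(1)$ windows.

For the listing, sweep the windows in increasing order. Maintain clusters and
grains by union-find on the sorted edges of the Euclidean minimum spanning tree.
The tree edges with length in $(2\eps r/n,4r]$ identify the clusters with $L>0$
and their grains. There are at most $L$ such edges in a cluster. We list the
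members of the light grains only.
\end{proof}

Until the end of Section~\ref{box-sec}, we fix a window and a cluster $C$ with
$L>0$, and we rescale so that $r=1$. For $0\le s\le1/\lambda$ and
$1\le t\le\lambda$, put
\[
\beta(s,t)=\rank\big(\homo_1(\X_s(C))\to\homo_1(\X_t(C))\big).
\]

\topic{Grid and walls.}
Let $p^*$ be a heavy point. Take a cubical grid of side $\eps$ with a vertex $o$
within distance $\eps$ of $p^*$. By a symbolic perturbation of $o$, no Voronoi
vertex lies in a grid plane and no Voronoi edge meets a grid line. The
{\em walls} are the grid planes on which one coordinate differs from that of $o$
by $5+10k$, $k\in\mathbb{Z}$. They cut space into closed cubes called
{\em unit boxes}. Every heavy point is within $3\eps$ of $o$, so it is at distance
more than $4$ from every wall.

Let $Q$ be the complex of all grid cubes that lie in a ball of radius $3/2$
around $p^*$ or around a light point. It has $O(L)$ cells. It contains
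$\X_\lambda(C)$ and lies in the open $2$-neighborhood $U$ of $C$.

\topic{The birth graph.}
Let $g(p)=o$ for heavy $p$, and let $g(p)$ be a nearest grid vertex for light $p$.
For each edge $pq$ of $Y_{1/\lambda}$ in $C$ that has a light endpoint, choose a
grid path of $O(1)$ edges from $g(p)$ to $g(q)$, running along the cubes met by the
segment $g(p)g(q)$. The path lies within distance $5\eps$ of the segment $pq$.
Since $1/\lambda+5\eps<1$, each of its points is within distance $1$ of $p$ or $q$.

The {\em birth graph} $B$ consists of these edges of $Y$, with all heavy points
identified to one vertex. We subdivide $pq$ into one {\em arc} for each edge of
its grid path, or keep it as a single arc if the path is constant. Each of these
arcs has {\em weight} $|p-q|/2$. The graph $B$ has $O(L)$ arcs and maps to the
$1$-skeleton of $Q$. We write $\tilde x$ for the image of a $1$-chain $x$. Let
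$B_s$ be the subgraph of arcs of weight at most $s$, and $\cyc_1(B_s)$ its cycle
space.

\begin{proposition}
For $s\le1/\lambda$ and $t\ge1$, the classes $[\tilde x]$ with $x\in\cyc_1(B_s)$
form the image of $\homo_1(\X_s(C))$ in $\homo_1(\X_t(C))$.
\label{birth-prop}
\end{proposition}
\begin{proof}
By the nerve theorem, $\homo_1(\X_s(C))$ is generated by closed polygons on $C$
with edges of length at most $2s$. Since $\lambda s\le t$,
Proposition~\ref{yao-prop} shows that the image consists of the classes of the
cycles of $Y_s$ in $C$.

Contracting the heavy grain maps these cycles onto $\cyc_1(B_s)$. Indeed, for
$s\ge\eps/n$ the heavy grain induces a connected subgraph of $Y_s$, by
Proposition~\ref{yao-prop}. For smaller $s$, no edge of $Y_s$ leaves the grain.

Let a cycle $z$ contract to $x$. An edge $pq$ of $z$, its grid path, and the
segments $pg(p)$ and $qg(q)$ all lie in the $5\eps$-neighborhood of $pq$. If both
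ends are heavy, we take the path to be the point $o$. This neighborhood is convex
and lies in $\X_1(C)$. So $z$ and $\tilde x$ are homologous in $\X_1(C)$.
\end{proof}

\topic{The death graph.}
For each of the $N_C$ Voronoi edges $e$, orient the segment $e\cap\X_2$ and cut it
where it crosses a wall. The pieces are the arcs of the {\em death graph} $D$, and
they have weight $\alpha(e)$. Each segment has length at most $4$, so there are
$O(N_C)$ arcs. A vertex of $D$ at distance exactly $2$ from $P$ is {\em grounded}.
The other vertices are Voronoi vertices and cut points, and they lie in $U$. Let
$D_t$ be the subgraph of arcs of weight greater than $t$. It is disjoint from
$\X_t$.

For a $2$-chain $y$ of $Q$ and an arc $a$ of $D$, let $y\cdot a$ be their
intersection number. A crossing at a cut point is counted for the arc that starts
there. A {\em potential} is an $\ff$-valued function on the vertices of $D$ that
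vanishes at the grounded ones.

\begin{proposition}
Let $x\in\cyc_1(B_{1/\lambda})$ and $1\le t\le\lambda$. The cycle $\tilde x$ bounds
in $\X_t(C)$ if and only if there are a $2$-chain $y$ of $Q$ and a potential
$\phi$ with
\begin{equation}
\partial y=\tilde x,\qquad
y\cdot a=\phi({\rm head}\,a)-\phi({\rm tail}\,a)\quad\text{for all arcs $a$ of }D_t .
\label{link-eq}
\end{equation}
\label{death-prop}
\end{proposition}
\begin{proof}
Suppose that $\tilde x=\partial y_0$ for a singular chain $y_0$ in
$\X_t(C)\subseteq|Q|$. Let $Z\subset\X_t$ be the support of $\tilde x$. Choose a
cubical chain $y$ in the class of $y_0$ in $\homo_2(|Q|,Z)$. As $Z$ is a graph,
$\partial y=\tilde x$. Let $\gamma$ be a chain of $D_t$ whose boundary is
supported on grounded vertices. Then $\gamma$ misses $Z$ and $\partial\gamma$
misses $|Q|$, so the intersection number with $\gamma$ is well defined on
$\homo_2(|Q|,Z)$. It vanishes on $y_0$ because $\gamma$ misses $\X_t$. Thus the
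cochain $a\mapsto y\cdot a$ vanishes on all cycles of the graph obtained from $D_t$
by identifying the grounded vertices. It is therefore the coboundary of a
potential.

Conversely, assume~(\ref{link-eq}). A slight increase of $t$ changes neither $D_t$
nor the homology of $\X_t$, so we may assume that $t$ is not a value of $\alpha$.
Clip the Voronoi diagram to a large cube that contains $\X_2$ and all Voronoi
vertices in its interior. With the exterior of the cube, this gives a cell
decomposition of $S^3$. A cell that meets $\X_t$ is convex and meets $\X_t$ in a
convex set containing a relative interior point of the cell. Project radially
from these points, treating the cells in order of decreasing dimension. This
deformation retracts $S^3\setminus\X_t$ onto the subcomplex of cells that miss
$\X_t$. Hence $\homo_1(S^3\setminus\X_t)$ is generated by cycles $\gamma$ made of
edges $e$ of this subcomplex.

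Extend $\phi$ by zero to all vertices outside $U$. Then
$y\cdot e=\phi({\rm head}\,e)-\phi({\rm tail}\,e)$ for each such edge. If $e$
misses $U$, both sides are zero. Otherwise we sum~(\ref{link-eq}) over the arcs of
$e$, noting that an end of $e$ beyond a grounded vertex lies outside $U$. So the
linking number $y\cdot\gamma$ of $\tilde x$ with every generator $\gamma$ is zero.
By Alexander duality, the linking pairing of $\homo_1(\X_t)$ with
$\homo_1(S^3\setminus\X_t)$ is nondegenerate. Hence $\tilde x$ bounds in $\X_t$,
and so in $\X_t(C)$, which is a union of components of $\X_t$.
\end{proof}

\topic{The linking matrix.}
Let $A$ be the matrix of the linear system in the unknowns $(x,y,\phi)$ given by
$\partial x=0$ and the equations~(\ref{link-eq}), taken over all arcs of $D$. Its
indices are as follows.
\begin{center}
\begin{tabular}{l|l|l}
 & static & timed\\ \hline
rows & vertices of $B$, edges of $Q$ & arcs of $D$, by decreasing weight\\
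columns & ungrounded vertices of $D$, squares of $Q$ & arcs of $B$, by increasing weight
\end{tabular}
\end{center}
Ties are broken arbitrarily. The matrix has $O(N_C+L)$ nonzero entries. It can be
built in $O((N_C+L)\log n)$ time, locating points in the grid by binary search.
Let $A(s,t)$ be the submatrix formed by the static indices and the arcs of $B_s$
and $D_t$. We call two such weighted matrices {\em equivalent} if the ranks of
their submatrices $A(s,t)$ differ by a function of $s$ plus a function of $t$.

\begin{proposition}
In $A$, or in any equivalent matrix, consider the pivots whose row weight $d$ is
at most $\lambda$, and let $b$ denote the column weight. The intervals $[b,d)$,
with multiplicity, are the long bars of $C$ in the window.
\label{pivot-prop}
\end{proposition}
\begin{proof}
Let $0\le s\le1/\lambda$ and $1\le t\le\lambda$. Project the null space of
$A(s,t)$ to the coordinate $x$. By Propositions~\ref{birth-prop}
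and~\ref{death-prop}, the image has dimension $\dim\cyc_1(B_s)-\beta(s,t)$. The
kernel of the projection depends only on $t$, and the number of columns only on
$s$. Hence
\[
\rank A(s,t)=\beta(s,t)+F(s)+G(t)
\]
for some functions $F$ and $G$, and the same is true of any equivalent matrix.
No timed column has weight $0$, and $\beta(0,t)=0$. By~(\ref{count-eq}), the
number of pivots with $b\le s$ and $t<d\le\lambda$ is therefore
$\beta(s,t)-\beta(s,\lambda)$. This is the number of bars satisfying the same
inequalities. These counts determine both multisets.
\end{proof}

\section{Box tree}
\label{box-sec}
Every static index has a {\em site}, which is a cell of $Q$ or the position of a
vertex of $B$ or $D$. Assign each arc, with all the entries of its row or column,
to a unit box that contains it. Assign the entries of $\partial y$ in the column
of a square to a unit box that contains the square. An entry assigned to a box
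then involves only static indices whose sites lie in that box. So boxes interact
only through sites on walls, and there are few of these.

\begin{observation}
Let $k(\Pi)$ be the number of light points within distance $2$ of a wall $\Pi$.
Then $O(k(\Pi))$ static indices have their sites in $\Pi$.
\label{wall-obs}
\end{observation}
\begin{proof}
Recall that no heavy point is within distance $4$ of $\Pi$. So a cell of $Q$ or a
vertex of $B$ in $\Pi$ arises from one of the $k(\Pi)$ light points, and each of
these gives rise to $O(1)$ of them. An ungrounded vertex of $D$ in $\Pi$ is a
transversal crossing of a Voronoi edge whose generators are among the same $k(\Pi)$
points. It is thus a vertex of the section by $\Pi$ of the Voronoi diagram of
these points. This section has at most $k(\Pi)$ convex regions, and hence at most
$2k(\Pi)$ vertices.
\end{proof}

\topic{Choosing the octree.}
In each coordinate direction, the values $k(\Pi)$ sum to at most $L$. Let $W_1$ be
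the set of all walls. For $R=1,2,4,\ldots$, obtain $W_{2R}$ from $W_R$ by keeping
every second wall in each direction, choosing the parity with the smaller sum of
$k(\Pi)$. The sum over $W_R$ is then at most $3L/R$. The cubes cut out by $W_R$
are the {\em boxes of size $R$}. Such a box contains $O(R^3)$ grid cells.

When $R>L$, no wall of $W_R$ meets the connected set $\X_2(C)$, so a single box
contains all sites in its interior. It is the root of an octree of height
$O(\log(L+1))$, in which we keep only the boxes that have entries assigned to them.
There are $O(L)$ such boxes of each size. For a box $v$, let $\sigma_v$ be the
number of static indices with sites on the surface of $v$. If $v$ has size at
least $2$, let $w_v$ be the sum of $\sigma_u$ over its eight half-size sub-boxes
$u$, so that $\sigma_v\le w_v$. A site lies in at most eight boxes of one size, so
Observation~\ref{wall-obs} gives
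\begin{equation}
\sum_{v\text{ of size }R}w_v=O(L/R).
\label{load-eq}
\end{equation}

\topic{Thinning a box.}
An individual box may contain many more arcs than grid cells. We remove the excess
by using the graph structure. In doing so, we allow an arc of $D$ in a box $v$ to
be any row of the form
\[
\phi({\rm tail})-\phi({\rm head})+\ell\cdot y,
\]
where the {\em label} $\ell$ is a vector indexed by the squares of $Q$ in $v$. The
head may equal the tail. In the same way, an arc of $B$ is a column with two end
vertices and a label indexed by the edges of $Q$ in $v$.

\begin{proposition}
Let $m$ arcs be assigned to a box $v$ of size $R$ and its sub-boxes. In
$O(m\log m+mR^{3(\omega-1)})$ time, they can be replaced by
$\min\{m,O(R^3+\sigma_v)\}$ or fewer arcs in $v$ so that the matrix stays equivalent.
\label{thin-prop}
\end{proposition}
\begin{proof}
We treat $D$. The argument for $B$ is the transpose. Identify the grounded
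vertices. Call this vertex and the vertices on the surface of $v$
{\em terminals}. Every other vertex in $v$ has all its arcs in $v$.

Compute the greedy spanning forest of the arcs in row order. An arc outside the
forest closes a cycle with earlier arcs. By adding these rows to it with suitable
signs, we turn it into a loop. All the new labels are obtained in $O(mR^3)$ time
from the label sums along paths to the roots of the forest. Among the loops, keep
only the greedy basis of the labels, which has $O(R^3)$ members. None of this
changes the rank of any $A(s,t)$.

If a non-terminal vertex is a leaf of the forest, its column has a single nonzero
entry. Deleting the arc at this leaf lowers the rank by one exactly when the arc
is in $D_t$, which is a function of $t$. If a non-terminal has two forest arcs,
add the earlier to the later with the sign that cancels the vertex. The vertex
becomes a leaf, and we delete the earlier arc. These steps take $O(mR^3)$ time in
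all. Afterwards every non-terminal on the forest has degree at least three, so the
forest has $O(\sigma_v+1)$ arcs.
\end{proof}

\topic{Pruning the octree.}
First we thin every unit box. This takes $O((N_C+L)\log n)$ time and leaves $O(L)$
arcs. Call a box $v$ of size $R\ge2$ {\em crowded} if $w_v>R^3$. We turn every
maximal crowded box into a leaf, after thinning it and all its sub-boxes from the
bottom up. Let $T$ be the resulting tree. For a leaf $v$ of $T$, the entries
assigned to it form a matrix $A_v$. The sum of these matrices is equivalent to $A$.

For a node $v$ of $T$, let $\partial v$ be the set of indices that occur both in a
leaf below $v$ and in a leaf not below $v$. Here a leaf counts as being below
itself. Let $c_v$ be the number of timed indices below $v$. Define the
{\em front size}
\begin{equation}
f_v=\begin{cases}
1+\text{the number of indices of }A_v & \text{if $v$ is a leaf,}\\
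1+\sum_{u\text{ child of }v}|\partial u| & \text{otherwise.}
\end{cases}
\label{front-eq}
\end{equation}

\begin{proposition}
The tree $T$ and the matrices $A_v$ can be built in $O((N_C+L^\eta)\log n)$ time,
and
\[
\sum_{v\in T}(c_v+f_v)f_v^{\omega-1}=O(L^\eta).
\]
\label{tree-prop}
\end{proposition}
\begin{proof}
By~(\ref{load-eq}), a crowded box has size $O(L^{1/4})$. Consider a sub-box $u$ of
size $S\ge2$ in a crowded leaf. Once its children are thinned, it holds
$O(S^3+w_u)$ arcs. Apart from sorting, thinning $u$ costs
$O(S^{3\omega}+w_uS^{3\omega-3})$. Fix $S$ and sum over $u$. The second terms
contribute $O(LS^{3\omega-4})=O(L^{3\omega/4})$. Within a crowded leaf $v$ of size
$R$, the first terms contribute $O(R^{3\omega})=O(w_vR^{3\omega-3})$.
By~(\ref{load-eq}), these too sum to $O(L^{3\omega/4})$. There are $O(\log n)$
values of $S$, sorting costs $O(L\log^2(L+1))$ in all, and $3\omega/4\le\eta$. This
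gives the construction time.

A leaf $v$ of size $R$ is the root or has a parent that is not crowded. So
$\sigma_v\le8R^3$, and $A_v$ has $O(R^3)$ indices. It follows that every node of
size $R$ has $c_v=O(\min\{R^3,L\})$. An internal node has $f_v\le1+w_v$ and
$w_v\le R^3$. A crowded leaf has $f_v=O(R^3)$ and $R^3<w_v$.

Unit boxes and nodes with $w_v=0$ have $f_v=O(1)$, and they contribute
$O(L\log(L+1))$ to the sum. Every other node has $f_v=O(\min\{w_v,R^3\})$.
By~(\ref{load-eq}), those of size $R$ contribute at most a constant times
\[
\min\{R^3,L\}\sum_v w_v^{\omega-1}
=O\big(\min\{R^3,L\}\,(L/R)^{\omega-1}\big).
\]
This bound is $O(L^{(2\omega+1)/3})$ at $R=L^{1/3}$ and decays geometrically on
both sides.
\end{proof}

\section{Extracting bars}
\label{extract-sec}
It remains to find the pivots. Nested dissection does not apply directly, since
the order of the timed indices is unrelated to the tree. We therefore combine it
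with a recursion over time. The next statement involves no geometry.

\begin{proposition}
Let $T$ be a rooted tree of height less than $h$ in which each node has $O(1)$
children. Let a matrix with $c$ timed indices be given as a sum of matrices $A_v$
over the leaves of $T$. Suppose that each timed index occurs in one leaf and each
static index in $O(1)$ leaves. With $c_v$ and $f_v$ defined as
in~{\rm(\ref{front-eq})} and above it, the pivots can be computed in time
\[
O\Big(h\log(c+2)\sum_{v\in T}(c_v+f_v)f_v^{\omega-1}\Big).
\]
\label{dissect-prop}
\end{proposition}
\begin{proof}
First we arrange that no row is shared. Let a static row be the sum of parts
$a_1,\ldots,a_k$ from different leaves. Introduce static columns
$\xi_2,\ldots,\xi_k$, and replace the parts by the separate static rows
$a_1+\xi_2+\cdots+\xi_k$ and $a_i-\xi_i$ for $i\ge2$. This adds $k-1$ to every
$\rk(i,j)$, so it preserves the pivots. The front sizes grow by a constant factor.
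From now on $\partial v$ consists of static columns, and we keep $\partial v$ and
$f_v$ fixed.

In the recursion, some indices are deleted, some become static, and some subtrees
are collapsed into leaves. Let $k_v$ be the current number of timed indices below
$v$. The {\em order} $m_v$ of a node is its number of indices if it is currently a
leaf, and $f_v$ otherwise. Every leaf will satisfy $k_v\le f_v$. We use three
operations.

\vspace{0.05in}\noindent
{\it Scanning.}
Given $j$, we compute $\delta_j(i)$ for all timed rows $i$ in
$O(\sum_vm_v^\omega)$ time. Ignore the timed columns after the $j$th, and order
the static rows arbitrarily before the timed ones. We need the greedy basis of the
rows. Proceed from the bottom up. At $v$ we have the rows of the leaf, or the rows
passed up by the children. Call their columns outside $\partial v$ {\em inner}. No
other remaining row has an entry in an inner column.

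Compute the greedy basis $I_2$ of the rows at $v$. The rows outside $I_2$ depend
on earlier rows and are discarded. Next compute the greedy basis
$I_1\subseteq I_2$ of the restrictions to the inner columns. Clear the inner
entries of each row of $I_2\setminus I_1$ by subtracting earlier rows of $I_1$.
The rows of $I_1$ now occur in no linear dependence, so they belong to the global
greedy basis and can be set aside. The rows of $I_2\setminus I_1$ are independent
and supported on $\partial v$. There are at most $|\partial v|$ of them, and we
pass them up. The work at $v$ is $O(m_v^\omega)$.

\vspace{0.05in}\noindent
{\it Condensing.}
We reduce a leaf $v$ to $O(|\partial v|+k_v)$ indices in $O(m_v^\omega)$ time,
preserving the pivots. Consider the block formed by its static rows and its static
columns outside $\partial v$. These indices occur in no other leaf. Take the Schur
complement with respect to a maximal nonsingular submatrix of the block. This
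affects only $A_v$, and it lowers every $\rk(i,j)$ by the same constant. What
remains of the block is zero. Its columns are supported on at most $k_v$ timed
rows, and its rows on at most $|\partial v|+k_v$ columns. We keep a basis of these
columns and a basis of these rows.

\vspace{0.05in}\noindent
{\it Trimming.}
We collapse each topmost node $v$ with $k_v\le f_v$ into a leaf. To do so, we
traverse its subtree from the bottom up. We condense each leaf, and at an internal
node $u$ we unite the condensed children and condense the result. The work at $u$
is $O((m_u+k_u)^\omega)$. Nodes of equal depth have disjoint subtrees, so
$\sum_uk_u^\omega\le hk_v^\omega\le hk_vf_v^{\omega-1}$. Thus trimming costs
\[
O\Big(\sum_vm_v^\omega+h\Phi\Big),\qquad\text{where }\ \Phi=\sum_vk_vf_v^{\omega-1}.
\]
After trimming, an internal node has $k_v>f_v$, and so
$m_v^\omega\le k_vf_v^{\omega-1}$. A leaf has $m_v=O(|\partial v|+k_v)$, where
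$k_v\le f_v$, and $|\partial v|$ is at most the front size of its parent, or zero
at the root. Since degrees are bounded, a trimmed instance satisfies
\begin{equation}
\sum_vm_v^\omega=O(\Phi).
\label{phi-eq}
\end{equation}

\noindent
{\it The recursion.}
Take a trimmed instance with $J$ timed columns. If it has no timed row or no timed
column, we stop. Scan for $\delta_0$ and $\delta_J$. If $J=1$, these reveal the
pivot, if there is one. Otherwise scan also for $j=\lfloor J/2\rfloor$, and form
one instance for each of the ranges $(j_1,j_2)=(0,j)$ and $(j,J)$. In this
instance,
\begin{itemize}
\item the timed columns up to $j_1$ become static, and those after $j_2$ are deleted;
\item the timed rows with $\delta_{j_1}=1$ become static, and those with
$\delta_{j_2}=0$ are deleted.
\end{itemize}
Let $j_1\le j'\le j_2$, and consider the greedy basis of the timed rows modulo the
static rows, on the columns up to $j'$. By monotonicity of $\delta$, the rows made
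static belong to this basis and the deleted rows do not. A greedy basis does not
change when some of its members are moved to the front or some non-members are
removed. Hence $\delta_{j'}$ is unchanged on the rows that stay timed. So the new
instance has exactly the pivots in columns $j_1+1,\ldots,j_2$. We trim both
instances and recurse.

By~(\ref{phi-eq}), the three scans and the two trimmings cost $O(h\Phi)$, with
$\Phi$ taken in the parent instance. The two new instances have disjoint sets of
timed indices. So the values of $\Phi$ on one level of the recursion sum to at
most $\sum_vc_vf_v^{\omega-1}$. There are $O(\log(c+2))$ levels. The initial
trimming adds $O(\sum_vf_v^\omega+h\sum_vc_vf_v^{\omega-1})$.
\end{proof}

\begin{newremark}
Fast matrix multiplication affects only the exponent $\eta$. With ordinary
Gaussian elimination, the algorithm takes $O(N\log N+n^{7/3}\log^4n)$ time. Any
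$\omega<5/2$ suffices for the worst-case bound $O(n^2\log n)$. The bound of $9/4$
on the exponent in the recent preprint~\cite{OAI26} would bring $\eta$ arbitrarily
close to $11/6$ in characteristic zero. We do not use it.
\end{newremark}

\vspace{0.1in}\noindent
{\it Proof of Theorem~\ref{main1-thm}}:
Proposition~\ref{short-prop} gives all bars except the long ones in $O(N\log N)$
time. We build $Y$ and list the clusters with $L>0$ for all windows, as in
Proposition~\ref{size-prop}. For each of them we build the linking matrix and its
box tree. Every static index occurs in at most eight leaves, so
Proposition~\ref{dissect-prop} applies with $h=O(\log n)$. By
Proposition~\ref{pivot-prop}, the pivots give the long bars of the cluster in the
window. By Proposition~\ref{tree-prop}, the time for one cluster is
$O(N_C\log n+L^\eta\log^2n)$. Since $L\le n$, Proposition~\ref{size-prop} bounds
the total by
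\[
O\Big(N\log n+n^{\eta-1}\log^2n\sum L\Big)=O(N\log n+n^\eta\log^4n).
\]
For $\omega=2.372$ we have $\eta<1.9147$.\qed

\vspace{0.1in}\noindent
{\it Proof of Theorem~\ref{main2-thm}}:
The Delaunay triangulation has $N=O(n^2)$ simplices. It can be constructed
deterministically in $O(n^2)$ time~\cite{Cha93} or in $O(N\log^2N)$
time~\cite{CSY97}. The upper bounds follow from Theorem~\ref{main1-thm}.
Edelsbrunner and Pach~\cite{EPach24} construct, for every $m\ge2$, a set of $2m+2$
points in $\real^3$ and a radius at which the first Betti number is $(m+1)^2-1$.
The corresponding bars have positive length. By stability, they survive a small
perturbation into general position.\qed

\section{Discussions}
Our algorithm is near-linear in the size of the Delaunay triangulation when
$N\ge n^{1.915}$, but not when $N$ is close to $n$. The main remaining question is
how far the term $n^\eta$ can be lowered. All of it is spent on the long bars. It
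would be about $n^{5/3}$ if the exponent of matrix multiplication were $2$, and we
have no lower bound that explains this value. We also make no claim about
arbitrary piecewise linear functions in $\real^3$, the subject of the first
question in~\cite{Dey19}.

The constants in Sections~\ref{long-sec} and~\ref{box-sec} are large. The
computation of short bars, in contrast, needs only sorting and union-find, and it
is valid in degree $1$ in every ambient dimension. It may be useful as a first
pass in existing software.

Both halves of the algorithm rely on the balls having equal radii. Is there a
comparable bound for weighted alpha complexes? In higher degrees, a simplex can
have three or more facets whose radii are close to its own, so the reduction to a
graph fails. It would be interesting to know whether the barcode of $n$ points in
$\real^4$, which again has $O(n^2)$ bars, can be computed in near-quadratic time.

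\end{document}
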